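# A short proof that completely complemented von Neumann algebras are injective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Christensen–Sinclair and Pisier proved that a von Neumann algebra which is the range of a completely bounded projection on $B(H)$ is injective. We give an elementary proof: choose a projection of least cb norm, and observe that unless it is contractive, its norm can be lowered on a corner. The proof uses no dilations, traces, type decomposition or modular theory. As a supplement, we use the same corner inequality to show that a bounded projection is enough.

## 1. Introduction

Throughout, $A$ is a unital C\*-algebra, and $M\subseteq A$ is a C\*-subalgebra with the same unit which is a von Neumann algebra. No separability is assumed. A *retraction* is a linear map $A\to M$ that fixes $M$ pointwise. From now on, *projection* means a self-adjoint idempotent. A von Neumann algebra $M\subseteq B(H)$ is *injective* if there is a retraction $B(H)\to M$ of norm one.

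**Theorem A.** *The following are equivalent.*

1. *There is a retraction $A\to M$ of norm one.*
2. *There is a completely bounded retraction $A\to M$.*
3. *There is a bounded retraction $A\to M$ which is an $M$-bimodule map.*

For $A=B(H)$ this is the main theorem of Christensen and Sinclair [CS1, Theorem 3.1].

### Previous proofs

For $A=B(H)$, the implication (3)⇒(1) is due to Bunce and Paschke [BP]. It builds on a hypertrace argument of Connes [Co] and on Takesaki's crossed product decomposition of type III algebras.

The implication (2)⇒(1) was proved independently in [CS1] and by Pisier [P3]. Christensen and Sinclair write the retraction as $S\pi(\cdot)T$, using the representation theorem for completely bounded maps. They then pass to minimal invariant sets for a semigroup of averaging operators, first for $T$ and then for $S$, and finish by quoting [BP]. Pisier's approach uses complex interpolation. Versions for ambient algebras other than $B(H)$ are in [P2] and [CS2], and we do not claim that extension as new.

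### What is new

The main contribution is the proof of Theorem A in Section 2. It makes one extremal choice, a retraction of least cb norm, and uses it twice.

- An estimate for a column with two blocks shows that this retraction is already a right module map. This replaces the dilation and the minimal invariant sets.
- Inverting one of its values on a spectral subspace shows that it is contractive. This replaces the Bunce–Paschke theorem, which becomes a corollary.

The proof of (2)⇒(1) uses only weak\* compactness, the spectral theorem and polar decomposition. Tomiyama's theorem is used only for the classical implication (1)⇒(3).

Two ideas come from the proof of [CS1, Lemma 2.1], whose methods go back to Kadison and Sakai. One is to cut by a spectral projection of an off-diagonal term. The other is to pass from a projection to its central support by partial isometries. No result of [CS1] is used.

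The method also answers the question, raised in [P1] and [CS1], of whether complete boundedness is needed.

**Theorem B.** *If there is a bounded retraction $A\to M$, then there is one of norm one. In particular, a von Neumann algebra that is complemented in $B(H)$ as a Banach space is injective.*

Injectivity of a complemented algebra was known when $M\cong M\mathbin{\overline\otimes}M$ [P1], when $M\cong M_n(M)$ for some $n\ge2$ ([HP] together with Theorem A), and when $M$ is properly infinite or a tensor product of two type II₁ algebras [CS1]. It was also known for II₁ factors with property Γ [Ch] or with nontrivial fundamental group [CW]. We know of no earlier proof of the general case. Theorem B is proved in Section 3 and plays no part in the proof of Theorem A.

### Notation

For a linear map $T$, let $T_n$ be its entrywise action on $n\times n$ matrices. Put $\|T\|_n=\|T_n\|$ and $\|T\|_{cb}=\sup_n\|T\|_n$. We give the maps $A\to M$ the topology of pointwise weak\* convergence. In this topology bounded closed sets are compact, and all these norms are lower semicontinuous.

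Let $f\in M$ be a nonzero projection. Its central support in $M$ is denoted $c(f)$. A *retraction at $f$* is a retraction $fAf\to fMf$. Every retraction $P:A\to M$ gives a retraction at $f$, namely
$$P^f(y)=fP(y)f\qquad(y\in fAf).$$

## 2. Proof of Theorem A

The first lemma spreads a retraction from a corner to its central support without increasing the cb norm.

**Lemma 1.** *Let $Q$ be a completely bounded retraction at $f$, and let $z=c(f)$. There is a linear map $R:A\to zM$ with $R(m)=zm$ for $m\in M$ and $\|R\|_{cb}\le\|Q\|_{cb}$.*

*Proof.* Take a maximal family of nonzero partial isometries $v_i\in fM$ with mutually orthogonal initial projections. Then $\sum v_i^*v_i=z$. Indeed, if $p=z-\sum v_i^*v_i$ were nonzero, then $fMp\ne0$, and polar decomposition would enlarge the family.

For a finite set $F$ of indices, put
$$R_F(x)=\sum_{i,j\in F}v_i^*\,Q(v_ixv_j^*)\,v_j\in zM .$$
The column $(v_i)_{i\in F}$ is a contraction, so $\|R_F\|_{cb}\le\|Q\|_{cb}$. For $m\in M$ we have $R_F(m)=p_Fmp_F$, where $p_F=\sum_{i\in F}v_i^*v_i$ increases to $z$. Let $R$ be a cluster point of the net $(R_F)$. ∎

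The second lemma shows that a failure of the module property lowers the norm on a corner.

**Lemma 2.** *Let $P:A\to M$ be a bounded retraction, $x\in A$ a contraction and $e\in M$ a projection. Suppose that $0<\delta<\|P(x(1-e))e\|$. Then there is a nonzero projection $f\in M$ such that*
$$\|P^f\|_n^2+\delta^2\le\|c(f)P\|_{2n}^2\qquad\text{for all }n\ge1 .$$

*Proof.* Put $a=P(x(1-e))e$, and let $f$ be the spectral projection of $a^*a$ for $[\delta^2,\infty)$. Then $0\ne f\le e$ and $fa^*af\ge\delta^2f$. Write $k=\|c(f)P\|_{2n}$. For a contraction $y\in M_n(fAf)$, consider the $2n\times n$ matrices
$$X=\begin{pmatrix}x(1-e)\otimes1_n\\ y\end{pmatrix},\qquad Y=\begin{pmatrix}af\otimes1_n\\ (P^f)_n(y)\end{pmatrix}.$$
We have $X^*X\le(1-e+f)\otimes 1_n\le1$. The matrix $Y$ is obtained from $X$ by applying $c(f)P$ entrywise, multiplying all entries by $f$ on the right, and multiplying the entries of the lower block by $f$ on the left. Hence $Y^*Y\le k^2f\otimes1_n$, and so
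$$(P^f)_n(y)^*\,(P^f)_n(y)\le(k^2f-fa^*af)\otimes1_n\le(k^2-\delta^2)f\otimes1_n. \qquad ∎$$

### Proof of (2)⇒(1)

**Step 1: choose $P$ of least cb norm on every central summand.** Fix $C$ such that the compact set $\mathcal P$ of retractions with cb norm at most $C$ is nonempty. For a central projection $z\in M$, let $K_z\subseteq\mathcal P$ be the set where $P\mapsto\|zP\|_{cb}$ attains its minimum. This set is nonempty and closed.

The sets $K_z$ have the finite intersection property. Given finitely many central projections, let $w_1,\dots,w_l$ be the atoms of the Boolean algebra they generate, and choose $P^{(i)}\in K_{w_i}$. Then $\sum w_iP^{(i)}$ belongs to $\mathcal P$ and to each of the given sets $K_z$, because
$$\|zT\|_{cb}=\max_{w_i\le z}\|w_iT\|_{cb}$$
whenever $T$ maps $A$ into $M$ and $z$ is a nonzero sum of atoms.

Choose $P\in\bigcap_zK_z$. Then
$$\|Q\|_{cb}\ge\|c(f)P\|_{cb}\quad\text{for every retraction $Q$ at any nonzero projection $f$.}\tag{$*$}$$
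Otherwise, with $z=c(f)$ and $R$ from Lemma 1, the retraction $R+(1-z)P\in\mathcal P$ would contradict $P\in K_z$.

**Step 2: $P$ is a right module map.** Let $x\in A$ be a contraction and $e\in M$ a projection. If $P(x(1-e))e\ne0$, Lemma 2 gives $f$ with $\|P^f\|_{cb}<\|c(f)P\|_{cb}$, contrary to $(*)$. So $P(x(1-e))e=0$, and the same holds with $e$ and $1-e$ interchanged. Therefore the right side of the identity
$$P(xe)-P(x)e=P(xe)(1-e)-P(x(1-e))e\tag{$**$}$$
vanishes. Projections span a norm dense subspace of $M$, so $P(xm)=P(x)m$ for all $m\in M$.

**Step 3: $P$ is contractive.** Suppose that $\|x\|\le1$ and that $a=P(x)$ satisfies $\|a\|>r>1$. Let $f\neq0$ be the spectral projection of $a^*a$ for $[r^2,\infty)$. Let $h$ be the inverse of $a^*af$ in $fMf$, and put $b=ha^*$. Then
$$b=fb,\qquad ba=f,\qquad \|b\|^2=\|bb^*\|=\|h\|\le r^{-2}.$$
Define $Q(y)=bP(xy)f$ for $y\in fAf$. By Step 2, $Q(m)=bam=m$ for $m\in fMf$, so $Q$ is a retraction at $f$. But
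$$\|Q\|_{cb}\le r^{-1}\|c(f)P\|_{cb}<\|c(f)P\|_{cb},$$
contrary to $(*)$. Hence $\|P\|=1$. ∎

### The remaining implications

(1)⇒(3) is Tomiyama's theorem [To]: a norm one retraction onto a C\*-subalgebra is a bimodule map.

(3)⇒(2) is a standard norming argument (compare [PSS]). Let $P$ be a bounded bimodule retraction and $x\in M_n(A)$. Put $T=P_n(x)$, and let $0<r<\|T\|$. Take a nonzero column of the spectral projection of $T^*T$ for $[r^2,\infty)$, and scale it to a column $\beta\in M_{n,1}(M)$ of norm one. Then $\beta^*T^*T\beta\ge r^2\beta^*\beta$, so $\|T\beta\|\ge r$. With $\alpha=(T\beta)^*/\|T\beta\|$ we get
$$r\le\|\alpha T\beta\|=\|P(\alpha x\beta)\|\le\|P\|\,\|x\|.$$
Thus $\|P\|_{cb}=\|P\|$. This completes the proof of Theorem A. ∎

## 3. Supplement: bounded retractions

For $n=1$, Lemma 2 involves only $2\times2$ matrices, and the next lemma controls these after passing to a corner. So we can run Step 2 approximately, by nearly minimizing the ordinary norm over all corners. The lemma is a familiar averaging argument; compare [CS1], [HP] and [CW].

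**Lemma 3.** *Let $P$ be a bounded retraction at $g$. Suppose $g$ is a sum of $n$ orthogonal equivalent projections in $M$, one of which is $p$. Then there is a retraction $Q$ at $p$ with $\|Q\|_n\le\|P\|$.*

*Proof.* Matrix units identify $gMg\subseteq gAg$ with $M_n(pMp)\subseteq M_n(pAp)$. Average over the scalar unitary matrices:
$$\widetilde P(x)=\int_{U(n)}\int_{U(n)}u^*P(uxv)v^*\,du\,dv .$$
This is a retraction of norm at most $\|P\|$. It is an $M_n(\mathbb C)$-bimodule map, so it equals $Q_n$ for a retraction $Q$ at $p$. ∎

Besides textbook facts from [Ta], we use the following case of the Bader–Gelander–Monod fixed point theorem [BGM, Theorem A].

> Let $V$ be the predual of a von Neumann algebra and $O\subseteq V$ a nonempty bounded set. There is a point of $V$ which minimizes $v\mapsto\sup_{o\in O}\|v-o\|$ and is fixed by every surjective linear isometry of $V$ that maps $O$ onto itself.

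It lets us start Connes's hypertrace argument [Co] from an almost invariant functional.

**Lemma 4.** *Suppose that $\varphi\in A^*$ extends a normal tracial state $\tau$ of $M$, and that*
$$\sup_{u\in U(M)}\|\varphi\circ\operatorname{Ad}u-\varphi\|<1 .$$
*Then there is a norm one retraction at some nonzero central projection of $M$.*

*Proof.* Apply the fixed point theorem to the orbit of $\varphi$ in $A^*=(A^{**})_*$. It gives an $\operatorname{Ad}U(M)$-invariant functional at distance less than $1$ from $\varphi$. Its hermitian part $\chi$ is invariant and satisfies $\|\chi|_M-\tau\|<1$. By uniqueness of the Jordan decomposition, the positive part $\psi=\chi_+$ is also invariant. Thus $\psi(mx)=\psi(xm)$ for $m\in M$ and $x\in A$.

For $\omega\in M^*$, write $\omega^{\rm nor}$ for its normal part. The map $\omega\mapsto\omega^{\rm nor}$ is a positive contractive $M$-bimodule map. Since $\|(\chi|_M)^{\rm nor}-\tau\|<1$, the finite normal trace $\sigma=(\psi|_M)^{\rm nor}$ satisfies
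$$\sigma(1)\ge(\chi|_M)^{\rm nor}(1)>0 .$$
Its support $z$ is therefore a nonzero central projection.

For $x\in A$, define $\omega_x\in M^*$ by $\omega_x(m)=\psi(xm)$. If $x$ and $m$ are positive, then $\omega_x(m)=\psi(m^{1/2}xm^{1/2})$. So for $x\ge0$ we have $0\le\omega_x\le\|x\|\,\psi|_M$, and hence
$$0\le\omega_x^{\rm nor}\le\|x\|\,\sigma .$$
By the Radon–Nikodym theorem for a finite trace, and by linearity, each $x\in A$ determines a unique $E(x)\in zM$ with $\omega_x^{\rm nor}=\sigma(E(x)\,\cdot\,)$. The map $E$ is linear and positive, and $E(m)=zm$ for $m\in M$. Hence $\|E\|=\|E(1)\|=1$. Restrict $E$ to $zAz$. ∎

### Proof of Theorem B

Let $P:A\to M$ be a bounded retraction. Call a nonzero projection $f\in M$ *good* if there is a completely bounded retraction at $f$. By Theorem A, this is equivalent to the existence of a norm one retraction at $f$.

It suffices to show that every nonzero projection $g\in M$ dominates a good one. Indeed, the central support of a good projection is good by Lemma 1. So a maximal orthogonal family $(z_i)$ of good central projections will have sum $1$. If $E_i$ is a norm one retraction at $z_i$, then $x\mapsto\sum_iE_i(z_ixz_i)$ is a norm one retraction $A\to M$.

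By shrinking $g$, we may assume that $gMg$ is abelian, of type III, or of type II₁. Replace $(A,M,P)$ by $(gAg,gMg,P^g)$. We must find one good projection.

**Abelian case.** A bounded map into a commutative C\*-algebra is completely bounded, so $1$ is good.

**Type III case.** For each $n$, the identity is a sum of $n$ orthogonal projections equivalent to $1$. Lemma 3, followed by conjugation with an isometry of $M$, gives a retraction $Q^{(n)}:A\to M$ with $\|Q^{(n)}\|_n\le\|P\|$. Any cluster point of this sequence is a completely bounded retraction, so $1$ is good.

**Type II₁ case.** Put $\eta=1/20$ and
$$\lambda=\inf\{\|Q\|:\ Q\text{ is a bounded retraction at some nonzero projection of }M\}.$$
Choose such a retraction with squared norm at most $\lambda^2+\eta^2$. Every projection in $M$ is a sum of two orthogonal equivalent projections. So Lemma 3 gives a nonzero projection $p$ and a retraction $Q$ at $p$ with
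$$\|Q\|_2^2\le\lambda^2+\eta^2 .$$

We now work in $N=pMp\subseteq B=pAp$, writing $1$ for $p$. Every corner of $N$ is a corner of $M$, so $\|Q^f\|\ge\lambda$ for every nonzero projection $f\in N$. Lemma 2 with $n=1$ therefore gives
$$\|Q(x(1-e))e\|\le\eta\|x\|$$
for all $x\in B$ and all projections $e\in N$. The identity $(**)$ holds for any linear map, so
$$\|Q(xe)-Q(x)e\|\le2\eta\|x\| .$$

The same bound holds with $e$ replaced by any positive contraction of $N$, since these lie in the norm closed convex hull of the projections. Each unitary $u\in N$ has the form $(2h-1)+i(2k-1)$ with $h,k$ positive contractions. Hence
$$\|Q(xu)-Q(x)u\|\le8\eta\|x\| .$$
The retraction $x\mapsto Q(x^*)^*$ has the same matrix norms as $Q$. Applying the argument to it gives $\|Q(ux)-uQ(x)\|\le8\eta\|x\|$. Thus
$$\|Q(uxu^*)-uQ(x)u^*\|\le16\eta\|x\|=\tfrac45\|x\|\qquad(x\in B,\ u\in U(N)).$$

Let $\tau$ be a normal tracial state on $N$. Then $\varphi=\tau\circ Q$ satisfies the hypothesis of Lemma 4 for $N\subseteq B$, and that lemma provides a good projection. ∎
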